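\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{enumerate}

\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\nocontentsline}[3]{}
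\newcommand{\tocless}[2]{\bgroup\let\addcontentsline=\nocontentsline#1{#2}\egroup}

\title{Uniform bounded elementary generation over rings of dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a finitely generated commutative ring of Krull dimension at most one, and let $n\geq 3$. We bound the number of elementary matrices needed to write an element of $E_n(A)$, explicitly and in terms of $n$ and the embedding dimension of $A$ alone. The bound is linear in the embedding dimension, and this order of growth is optimal. For domains the bound depends only on $n$: for instance, $63$ factors suffice in $E_3(A)$ for every order $A$ in every number field.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\tocless\subsection{} For a commutative ring $A$, let $E_n(A)\subset \SL_n(A)$ be the subgroup generated by the elementary matrices. Its \emph{width} $\wid_n(A)$ is the least $N\leq\infty$ such that every element of $E_n(A)$ is a product of at most $N$ of them. In \cite{CK}, Carter and Keller proved that the width is finite when $n\geq 3$ and $A$ is the ring of integers of a number field. Their bound grows with the number of primes dividing the discriminant.

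For normal rings this dependence has since been removed. Morgan, Rapinchuk and Sury \cite{MRS} treated rings of $S$-integers in number fields with infinitely many units, and Nica \cite{Nica} and Trost \cite{Trost} treated function fields. Kunyavski\u{\i}, Plotkin and Vavilov \cite{KPV} then obtained a bound valid for all Dedekind rings of arithmetic type. For imaginary quadratic fields it rests on a compactness argument and is not explicit.

\tocless\subsection{} Less is known for singular rings. Carter, Keller and Paige (see \cite{Morris}) bounded the width of an order in a number field in terms of $n$ and the degree of the field. To our knowledge, it has remained open whether the degree is needed, and what happens for rings with many irreducible components.

These questions also arise from a problem in dimension two. Van der Kallen \cite{vdK} showed that $\wid_n(\mathbb{C}[x])$ is infinite, and it is not known whether $\wid_n(\Z[x])$ is finite (see also \cite{Shalom}). If it is, the widths of all quotients of $\Z[x]$ must have a common bound. Kassabov and Nikolov \cite{KN} found such a bound for the finite quotients. The other proper quotients include all the rings $\Z[x]/(f)$ with $f\neq 0$, which have arbitrary degree and may be singular, reducible and non-reduced.

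\tocless\subsection{} The method of \cite{CK} starts from the following fact: if $M=\mat abcd$ has determinant one and $a^s\equiv 1$ modulo $b$ or modulo $c$, then $M^s$ has bounded length in $\SL_3$. One usually takes for $s$ the order or the exponent of the unit group modulo $b$, or modulo $c$. The common factors of the two resulting numbers are controlled by cyclotomic fields, whose position relative to ray class fields depends on the ring.

We use instead the order of the single element $a$. This order can be changed by commutators in the absolute Galois group, which leave every ray class untouched. As a result, the orders of $a$ modulo $b$ and modulo $c$ can be made \emph{coprime}, on all components at once, provided that certain power residue symbols are trivial. These symbols form the image of $M$ under a homomorphism defined on a relative group $SK_1(A,I)$. If $M$ is elementary, we can cancel them by a short word that comes from $K_2(A/I)$.

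\tocless\subsection{} Let $A$ be finitely generated of dimension at most one. Write $e(A)$ for the largest embedding dimension $\dim_{k(\fm)}\fm/\fm^2$ of $A_{\rm red}$ at a maximal ideal. Write $t(A)$ for the number of minimal primes $\fp$ such that $A/\fp$ is an order in a totally imaginary number field. Put
\[ r(A)=\min\{e(A),t(A)\},\qquad \nu(n)=\tfrac12(3n^2+n). \]
Our main result is the following.

\begin{thmintro}[see Theorem \ref{thm:main}]\label{intro:main}
Let $A$ be a finitely generated commutative ring of Krull dimension at most one. For every $n\geq 3$,
\[ \wid_n(A)\leq \nu(n)+48+10\,r(A). \]
If $A$ is reduced, $48$ can be replaced by $38$.
\end{thmintro}

\begin{corintro}[see Corollaries \ref{cor:domains} and \ref{cor:Zx}]\label{intro:cor}
Let $n\geq 3$.
\begin{enumerate}[\rm(i)]
\item Every subring $A$ of $\overline{\Q}$, or of an algebraic closure of $\F_p(x)$, satisfies $\wid_n(A)\leq \nu(n)+48$.
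\item For every non-zero ideal $J\subset \Z[x]$, each matrix in $\SL_n(\Z[x])$ is congruent modulo $J$ to a product of at most $\nu(n)+68$ elementary matrices.
\end{enumerate}
\end{corintro}

In positive characteristic, Theorem \ref{intro:main} gives a bound that is independent of the singularities. In characteristic zero there is no such bound, and the linear term in the embedding dimension is necessary.

\begin{thmintro}[see Theorem \ref{thm:lower}]\label{intro:lower}
Let $C_3$ be the cyclic group of order $3$, and fix $n\geq 3$. As $m\to\infty$,
\[ \bigl(\tfrac13-o(1)\bigr)m\ \leq\ \wid_n(\Z[C_3^m])\ \leq\ 10m+\nu(n)+48. \]
\end{thmintro}

A few comments on the scope of these results are in order.
\begin{enumerate}
\item We do not decide whether $\wid_n(\Z[x])$ is finite. Corollary \ref{intro:cor} shows that an infinite width could not be detected on the proper quotients of $\Z[x]$, even when they are taken all together.
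\item Uniform bounds follow for relative elementary groups, and for Chevalley groups of types $A$, $D$, $E$ and $F_4$ of rank at least two (see \ref{ssec:consequences}). We do not treat $\SL_2$ or the remaining types.
\item All the bounds are unconditional and effective. We have not tried to optimize the constants.
\end{enumerate}

\tocless\subsection{} Section \ref{sec:symbols} recalls the relative groups and the symbols that we need, and bounds the number of symbols in $K_2$ of a finite ring. Section \ref{sec:length} contains the matrix computations. In Section \ref{sec:main} we prove Theorem \ref{intro:main}, granting one arithmetic statement (Claim \ref{claim}), and then derive the corollaries and the lower bound. The Claim is proved in \ref{ssec:primes}.

\subsection*{Notations} Rings are commutative with unit, and ``finitely generated'' means finitely generated as a $\Z$-algebra. We write $e_{ij}(a)$ for the elementary matrices, and we view $\SL_n$ as the upper left block of $\SL_{n+1}$. For $g\in\SL_n(A)$, we let $\len_n(g)\leq\infty$ be the least number of elementary matrices of size $n$ with product $g$. An \emph{operation} is a left or right multiplication by one elementary matrix.

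A \emph{ring of $S$-integers} is a ring $\cO=\cO_{K,S}$, where $K$ is a global field and $S$ is a finite non-empty set of places that contains the archimedean ones. We call $\cO$ \emph{totally imaginary} if all the places in $S$ are complex. The number of roots of unity in $K$ is denoted by $w$.

\section{A recollection on symbols}\label{sec:symbols}

\subsection{Relative groups}\label{ssec:relative}
For an ideal $I$ of a ring $R$, let $\SL_n(R,I)$ be the kernel of reduction modulo $I$. Let $E_n(R,I)$ be the normal closure in $E_n(R)$ of the matrices $e_{ij}(a)$ with $a\in I$. Passing to the union over $n$, one sets $SK_1(R,I)=\SL(R,I)/E(R,I)$. There is an exact sequence
\begin{equation}\label{eq:exact}
K_2(R/I)\xrightarrow{\ \partial\ } SK_1(R,I)\longrightarrow SK_1(R),
\end{equation}
natural in $(R,I)$; see \cite[\S 6]{Milnor}. To compute $\partial\xi$, write $\xi$ as a word in the Steinberg generators $x_{ij}(a)$ over $R/I$, lift the entries to $R$, and take the class of the corresponding product of elementary matrices.

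We need the following part of the solution of the congruence subgroup problem.

\begin{thm}[{Bass--Milnor--Serre, \cite[Theorem 3.6 and Corollary 4.3]{BMS}}]\label{thm:BMS}
Let $\cO$ be a totally imaginary ring of integers.
\begin{enumerate}[\rm(i)]
\item For every non-zero ideal $I\subset w^3\cO$ there is an isomorphism $\kappa\colon SK_1(\cO,I)\to\mu_w$. It sends the class of $\mat abcd\in\SL_2(\cO,I)$, with $b\neq 0$, to the $w$-th power residue symbol $\bigl(\frac ba\bigr)_w$.
\item Let $\omega$ be a primitive cube root of unity and $\cO=\Z[\omega]$. Then $SK_1(\cO)=0$ and $SK_1(\cO,(\omega-1)^3\cO)\simeq\Z/3$.
\end{enumerate}
\end{thm}

\subsection{Symbols over finite rings}\label{ssec:DS}
We follow the conventions of \cite[III.5.10--5.11]{Weibel}. If $u=1-ab$ is a unit, the Dennis--Stein symbol is the element
\[ \langle a,b\rangle=x_{21}(-bu^{-1})\,x_{12}(-a)\,x_{21}(b)\,x_{12}(au^{-1})\,h_{12}(u)^{-1}\ \in K_2(R). \]
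Here $h_{12}(u)$ is a word of length $6$. Thus $\langle a,b\rangle$ is a word of length $10$ in the generators $x_{12}$ and $x_{21}$. Whenever the symbols are defined, one has
\[ \langle a,b\rangle=\langle b,a\rangle^{-1},\qquad
\langle a,b\rangle\langle a,c\rangle=\langle a,b+c-abc\rangle,\qquad
\langle a,bc\rangle=\langle ab,c\rangle\langle ac,b\rangle. \]
If $a$ is a unit, $\langle a,b\rangle$ equals the Steinberg symbol $\{a,1-ab\}$. For a nilpotent ideal $J$, the kernel of $K_2(R)\to K_2(R/J)$ is generated by the symbols $\langle a,b\rangle$ with $a\in J$ \cite[Theorem III.5.11.1]{Weibel}.

A bound of the following kind is the main step in \cite{KN}. We include a proof, because we need the subgroups $H_j$.

\begin{lem}\label{lem:local}
Let $B$ be a finite local ring of residue characteristic $p$, with maximal ideal $\fm=(x_1,\dots,x_e)$. Then each set $H_j=\{\langle x_j,f\rangle : f\in B\}$ is a $p$-subgroup of $K_2(B)$, and $K_2(B)=H_1\cdots H_e$.
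\end{lem}
\begin{proof}
The rule $f*g=f+g-x_jfg$ is a group law on the set $B$, whose cardinality is a power of $p$. The map $f\mapsto\langle x_j,f\rangle$ is a homomorphism for this law. This proves the first assertion.

Put $H=H_1\cdots H_e$. We prove that $H=K_2(B)$ by induction on the nilpotency index of $\fm$. If $\fm=0$, then $B$ is a finite field and $K_2(B)=0$. Otherwise, let $J$ be the last non-zero power of $\fm$. By induction $H$ surjects onto $K_2(B/J)$. So it suffices to show that $\langle a,b\rangle\in H$ for $a\in J$ and $b\in B$. Note that $a\fm=0$.

If $b=\sum f_jx_j$ lies in $\fm$, the relations above give
\[ \langle a,b\rangle=\prod_j\langle a,f_jx_j\rangle=\prod_j\langle af_j,x_j\rangle\in H. \]
If $b$ is a unit, write $b=\zeta(1+c)$, with $c\in\fm$ and $\zeta$ of order prime to $p$. Then
\[ \langle a,b\rangle=\langle a\zeta,1+c\rangle\langle a,\zeta\rangle=\langle a\zeta,1\rangle\langle a\zeta,c\rangle\,\{\zeta,1-a\zeta\}^{-1}. \]
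The first factor on the right is trivial, and the second lies in $H$ by the previous case. The third is trivial because the order of $1-a\zeta$ is a power of $p$.
\end{proof}

\begin{prop}\label{prop:symbols}
Let $B$ be a finite ring whose local factors have embedding dimension at most $e$. Let $\phi$ be a homomorphism from $K_2(B)$ to a product of $t$ finite cyclic groups. Then every element of the image of $\phi$ is the image of a product of $\min\{e,t\}$ Dennis--Stein symbols.
\end{prop}
\begin{proof}
The group $K_2(B)$ is the product of the groups $K_2$ of the local factors, and symbols can be chosen in each factor independently. We may therefore assume that $B$ is local. By Lemma \ref{lem:local}, the image $P$ of $\phi$ is a $p$-group and is the product of the subgroups $\phi(H_j)$, $1\leq j\leq e$. The vector space $P/P^p$ has dimension at most $t$, so it is spanned by the images of at most $t$ of these subgroups. By Nakayama's lemma, their product is $P$.
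\end{proof}

\section{Elementary length}\label{sec:length}

\subsection{Generalities} The function $\len_n$ is subadditive. It is invariant under inversion, under transposition, and under conjugation by signed permutation matrices. The next Lemma is standard, and we prove it to keep track of the constants.

\begin{lem}\label{lem:standard}
Let $A$ be a ring.
\begin{enumerate}[\rm(i)]
\item If $A$ is Noetherian of dimension at most one and $n\geq 3$, every matrix in $\SL_n(A)$ can be brought into $\SL_2(A)$ by at most $\nu(n)-7$ operations.
\item If $A$ is finite, then $\len_2(M)\leq 4$ for all $M\in\SL_2(A)$.
\item If $N\subset A$ is a nilpotent ideal, then $\len_3(g)\leq 10$ for all $g\in\SL_3(A,N)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $(a_1,\dots,a_k)$ be the last column of a matrix in $\SL_k(A)$, with $k\geq 3$. The ring $A/(a_3,\dots,a_{k-1})$ has stable rank at most $2$ by Bass's theorem \cite{Bass}. Adding multiples of $a_k$ to $a_1$ and $a_2$, we can thus make $(a_1,\dots,a_{k-1})$ unimodular. With $k-1$ further operations we make $a_k=1$, and with $2(k-1)$ more we clear the last row and column. The total cost is $\sum_{k=3}^n(3k-1)=\nu(n)-7$.

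(ii) Let $(a,b)$ be the first row of $M$. Since $A$ is semilocal, one operation makes $b$ a unit. A second one makes $a=1$, and two more clear the off-diagonal entries.

(iii) Add the third row to the first, so that the entry $(1,3)$ becomes a unit. Then add an $N$-multiple of the first row to the third, to make the entry $(3,3)$ equal to $1$. Four more operations clear the last row and column and leave a matrix in $\SL_2(A,N)$. The argument of (ii) applies to this matrix.
\end{proof}

\subsection{Powers of a matrix} The two statements below are versions of the key lemma of Carter and Keller \cite{CK}; compare also \cite{Nica}. They hold over any ring $A$.

\begin{lem}\label{lem:move}
Let $G=\mat{\alpha}{y\beta}{\gamma}{\delta}\in\SL_2(A)$ and $G'=\mat{\alpha}{\beta}{y\gamma}{\delta}$. If $\alpha\equiv 1\pmod y$, then $\len_3(G)\leq\len_3(G')+6$. If $\alpha\equiv -1\pmod y$, then $\len_3(G)\leq\len_3(G')+10$.
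\end{lem}
\begin{proof}
Write $\alpha=\epsilon+yz$ with $\epsilon=\pm1$. Denoting rows by $R_i$ and columns by $C_i$, perform the operations
\[ R_1\mapsto R_1+yR_3,\quad C_2\mapsto C_2-\beta C_3,\quad C_1\mapsto C_1-zC_3,\quad C_3\mapsto C_3-\epsilon yC_1. \]
They transform $G\in\SL_3(A)$ into
\[ \begin{pmatrix}\epsilon&0&0\\ \gamma&\delta&-\epsilon y\gamma\\ -z&-\beta&\epsilon\alpha\end{pmatrix}. \]
Two row operations remove the entries $\gamma$ and $-z$. After right multiplication by $\operatorname{diag}(\epsilon,1,\epsilon)$, the matrix is conjugate to $G'$ by a signed permutation matrix. Finally, $\operatorname{diag}(-1,1,-1)=(e_{13}(-2)e_{31}(1))^2$ has length at most $4$.
\end{proof}

\begin{prop}\label{prop:power}
Let $M=\mat abcd\in\SL_2(A)$ and let $s,s'\geq 1$.
\begin{enumerate}[\rm(i)]
\item If $a^s\equiv 1\pmod b$, then $\len_3(M^s)\leq 19$.
\item If $a^s\equiv 1\pmod b$ and $a^{s'}\equiv 1\pmod c$, with $s$ and $s'$ coprime, then $\len_3(M)\leq 38$.
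\end{enumerate}
\end{prop}
\begin{proof}
(i) In $\Z[T][\lambda]/(\lambda^2-T\lambda+1)$ write $\lambda^s=X+Y\lambda$, with $X,Y\in\Z[T]$ and $Y\neq 0$. Taking norms gives $X^2+TXY+Y^2=1$. Hence $Y$ divides $(X-1)(X+1)$. Since $\Z[T]$ is factorial, $Y=Y_1Y_2$ with $Y_1\mid X-1$ and $Y_2\mid X+1$.

Let $x,y,y_1,y_2\in A$ be the values of these polynomials at the trace of $M$. By the Cayley--Hamilton theorem $M^s=x+yM$. The first row of $M^s$ is therefore $(\alpha,\,y_1y_2b)$, where $\alpha=x+ya$. We have $\alpha\equiv 1\pmod{y_1}$ and $\alpha\equiv-1\pmod{y_2}$. As $M$ is triangular modulo $b$, we also have $\alpha\equiv a^s\equiv 1\pmod b$. Two applications of Lemma \ref{lem:move}, at a cost of $6+10$, lead to a matrix with first row $(\alpha,b)$. This matrix has length at most $3$, because one operation turns $\alpha$ into $1$.

(ii) Choose $u,u'\geq 1$ with $su-s'u'=1$, so that $M=M^{su}(M^{s'u'})^{-1}$. Apply (i) to $M$ with exponent $su$, and to the transpose of $M$ with exponent $s'u'$.
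\end{proof}

\section{The width in dimension one}\label{sec:main}

To apply Proposition \ref{prop:power}, we need the following statement for a single normal component. Its proof is deferred to \ref{ssec:primes}.

\begin{claim}\label{claim}
Let $\cO$ be a ring of $S$-integers, let $I\subset w^3\cO$ be a non-zero ideal, and let $M\in\SL_2(\cO,I)$. If $\cO$ is totally imaginary, assume that $\kappa(M)=1$. Then there are $z_1,z_2\in I$ such that the matrix
\[ Me_{12}(z_1)e_{21}(z_2)=\begin{pmatrix}a&b\\c&d\end{pmatrix} \]
has $b\neq 0$ and satisfies the following condition. For every $s\geq 1$ there is $z_3\in I$ such that $c'=c+(1+z_3)a$ generates a maximal ideal, and the order of $a$ in $(\cO/c'\cO)^\times$ is prime to $s$.
\end{claim}

It is essential that $s$ is arbitrary, because in the application it depends on all the components of the ring.

\subsection{Cancelling the symbols along the conductor}\label{ssec:proof}
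Let $A$ be reduced and finitely generated, of dimension at most one. Its normalization $\widetilde A$ is a finite $A$-module, and
\[ \widetilde A=F\times\cO_1\times\dots\times\cO_k, \]
where $F$ is a finite product of finite fields and each $\cO_i$ is a ring of $S$-integers. Exactly $t(A)$ of the $\cO_i$ are totally imaginary. Let $w_i$ be the number of roots of unity in the fraction field of $\cO_i$. The conductor of $A\subset\widetilde A$ has a non-zero component $\mathfrak c_i$ in each $\cO_i$. We put
\[ I_i=w_i^3\mathfrak c_i\neq 0,\qquad I=0\times I_1\times\dots\times I_k. \]
Then $I$ is an ideal of $\widetilde A$ contained in $A$, and $A/I$ is finite. Theorem \ref{thm:BMS}(i) gives a homomorphism
\[ \kappa_A\colon SK_1(A,I)\longrightarrow\prod_i SK_1(\cO_i,I_i)\simeq\prod_i\mu_{w_i}, \]
where the products run over the totally imaginary components.

\begin{prop}\label{prop:SL2}
With $A$ as above, every $M\in\SL_2(A)$ with trivial class in $SK_1(A)$ satisfies $\len_3(M)\leq 45+10\,r(A)$.
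\end{prop}
\begin{proof}
By Lemma \ref{lem:standard}(ii) for $A/I$, four operations turn $M$ into a matrix $M_1\in\SL_2(A,I)$. By \eqref{eq:exact}, the class of $M_1$ in $SK_1(A,I)$ lies in the image of $\partial$. Proposition \ref{prop:symbols}, applied to $\phi=\kappa_A\circ\partial$, provides a product $\xi$ of $r(A)$ Dennis--Stein symbols over $A/I$ with $\kappa_A(\partial\xi)=\kappa_A(M_1)$. Lifting the corresponding word to $A$, we obtain a matrix $h\in\SL_2(A,I)$ with
\[ \len_2(h)\leq 10\,r(A),\qquad \kappa_A(h)=\kappa_A(M_1). \]
So $M_2=M_1h^{-1}$ lies in $\SL_2(A,I)$ and satisfies $\kappa_A(M_2)=1$.

Apply Claim \ref{claim} to the image of $M_2$ over each $\cO_i$. Since $I$ is the product of the $I_i$, the elements obtained on the various components define elements $z_1,z_2\in I\subset A$. Write
\[ M_2e_{12}(z_1)e_{21}(z_2)=\begin{pmatrix}a&b\\c&d\end{pmatrix}. \]
The element $b$ is non-zero in every $\cO_i$. Hence $A/bA$ has dimension at most zero, and so it is finite. Let $s$ be the order of $a$ in $(A/bA)^\times$. Using the Claim with this $s$ on every component, we find $z_3\in I$ such that $c'=c+(1+z_3)a$ has the following property: the order $s'$ of $a$ in the unit group of $\widetilde A/c'\widetilde A$ is finite and prime to $s$. (The factor $F$ does not contribute, because $c'\equiv 1\pmod I$.)

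Write $a^{s'}-1=c'y$ with $y\in\widetilde A$. Then
\[ y=(a^{s'}-1)+(1-c')y\in A+I=A, \]
so that $a^{s'}\equiv 1\pmod{c'A}$. Left multiplication by $e_{21}(1+z_3)$ replaces $c$ by $c'$ and keeps the first row. By Proposition \ref{prop:power}(ii), the resulting matrix has length at most $38$. Altogether, $\len_3(M)\leq 4+10\,r(A)+3+38$.
\end{proof}

\begin{thm}\label{thm:main}
Let $A$ be a finitely generated ring of dimension at most one, and let $n\geq 3$. Every $g\in\SL_n(A)$ with trivial class in $SK_1(A)$, in particular every $g\in E_n(A)$, satisfies
\[ \len_n(g)\leq\nu(n)+48+10\,r(A). \]
If $A$ is reduced, $48$ can be replaced by $38$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:standard}(i), at most $\nu(n)-7$ operations turn $g$ into a matrix $M\in\SL_2(A)$, which again has trivial class. If $A$ is reduced, Proposition \ref{prop:SL2} concludes the proof. In general, apply that Proposition over $A_{\rm red}$ and lift the factorization to $A$. The lifted product differs from $M$ by an element of $\SL_3(A,N)$, where $N$ is the nilradical. By Lemma \ref{lem:standard}(iii), this costs at most $10$ more factors.
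\end{proof}

\subsection{Some consequences}\label{ssec:consequences}
For the rings in the first Corollary, no finiteness assumption is needed. Part (ii) should be compared with the relative results of \cite{Morris}, where the bound depends on the degree of the number field.

\begin{cor}\label{cor:domains}
Let $R$ be a subring of $\overline\Q$ or of an algebraic closure of $\F_p(x)$, and let $n\geq 3$.
\begin{enumerate}[\rm(i)]
\item One has $\wid_n(R)\leq\nu(n)+48$.
\item For every ideal $J\subset R$, each element of $E_n(R,J)$ is a product of at most $\nu(n)+58$ conjugates, under $E_n(R)$, of elementary matrices $e_{ij}(a)$ with $a\in J$.
\end{enumerate}
\end{cor}
\begin{proof}
(i) An element of $E_n(R)$ lies in $E_n(A)$ for some finitely generated subring $A\subset R$. This $A$ is a domain of dimension at most one, so $r(A)\leq 1$.

(ii) Let $D=\{(x,y)\in R\times R: x-y\in J\}$. If $g\in E_n(R,J)$, then $(1,g)$ lies in $E_n(D)$, hence in $E_n(A)$ for a finitely generated subring $A\subset D$. The ring $A$ is reduced, of dimension at most one, and has at most two minimal primes. Therefore $(1,g)=\prod_{k=1}^L e_{i_kj_k}((x_k,y_k))$ with $L\leq\nu(n)+58$. Put $h_k=e_{i_1j_1}(x_1)\cdots e_{i_kj_k}(x_k)$. Then $h_L=1$, and
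\[ g=\prod_{k=1}^L h_k\,e_{i_kj_k}(y_k-x_k)\,h_k^{-1}. \qedhere \]
\end{proof}

\begin{cor}\label{cor:Zx}
Let $J\subset P=\Z[x_1,\dots,x_m]$ be an ideal with $\dim P/J\leq 1$, and let $n\geq 3$. Every matrix in $\SL_n(P)$ is congruent modulo $J$ to a product of at most $\nu(n)+58+10m$ elementary matrices. For $m=1$ this applies to every non-zero ideal.
\end{cor}
\begin{proof}
By Suslin's theorem \cite{Suslin}, $\SL_n(P)=E_n(P)$. The local rings of $P$ at maximal ideals are regular of dimension $m+1$, so $e(P/J)\leq m+1$. Apply Theorem \ref{thm:main} to $P/J$ and lift the factors.
\end{proof}

The last Corollary uses Tavgen's rank reduction \cite{Tavgen}, whose short proof we recall.

\begin{cor}\label{cor:Chevalley}
Let $\Phi$ be an irreducible root system of rank at least two, simply laced or of type $F_4$. Let $A$ be a finitely generated ring of dimension at most one. Then every element of the elementary Chevalley group $E(\Phi,A)$ is a product of at most $(63+10\,r(A))\,|\Phi|$ root elements.
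\end{cor}
\begin{proof}
Let $L=63+10\,r(A)$, so that $\wid_3(A)\leq L$. Let $U^{\pm}$ be the subgroups generated by the positive and by the negative root elements, and put $X=(U^+U^-)^L$. Each simple root $\alpha$ lies in a subsystem $\Delta$ of type $A_2$ spanned by two simple roots. Write $U^\pm=U^\pm_\Delta V^\pm$, where $V^\pm$ are the unipotent radicals of the corresponding opposite parabolic subgroups.

The subgroup $E_\Delta$ generated by $U_\Delta^\pm$ is a quotient of $E_3(A)$, so it equals $(U^+_\Delta U^-_\Delta)^L$. It also normalizes $V^\pm$. Hence $X=E_\Delta(V^+V^-)^L$, and $X$ is stable under left multiplication by the root elements for $\pm\alpha$. As $\alpha$ varies these elements generate $E(\Phi,A)$, so $X=E(\Phi,A)$. Finally, each element of $U^\pm$ is a product of $|\Phi|/2$ root elements.
\end{proof}

\subsection{A lower bound for group rings}\label{ssec:lower}
Symbols on a ring with many components can generate a group much larger than the finite ring on which they are defined. This forces long words. The symbols that we use are familiar from the computation of $SK_1$ of abelian group rings in \cite{ADOS}.

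\begin{thm}\label{thm:lower}
For $n\geq 3$ and $m\geq 1$,
\[ \frac{\binom m3}{\binom{m+2}2+1+2\log_3 n}\ \leq\ \wid_n(\Z[C_3^m])\ \leq\ 10m+\nu(n)+48. \]
\end{thm}
\begin{proof}
The ring $A=\Z[C_3^m]$ is reduced and is generated by the standard generators $g_1,\dots,g_m$ of $C_3^m$. Thus $e(A)\leq m+1$, and the upper bound follows from Theorem \ref{thm:main}.

For the lower bound, let $\cO=\Z[\omega]$, $\pi=\omega-1$ and $\fq=\pi^3\cO$. By Theorem \ref{thm:BMS}(ii) and \eqref{eq:exact}, the map $\partial\colon K_2(\cO/\fq)\to SK_1(\cO,\fq)\simeq\Z/3$ is onto. The group $K_2$ of a local ring is generated by Steinberg symbols \cite{DS}, and $(\cO/\fq)^\times$ is generated by $-1$, $\omega$ and $1+\pi^2$. The symbols $\{u,u\}=\{u,-1\}$ have order at most two. It follows that $\partial\{\omega,1+\pi^2\}\neq 0$, and we identify this element with $1\in\Z/3$.

For $\mathbf a=(a_1,\dots,a_m)\in\F_3^m$, define $\chi_{\mathbf a}\colon A\to\cO$ by $g_i\mapsto\omega^{a_i}$. Let $J=\bigcap_{\mathbf a}\chi_{\mathbf a}^{-1}(\fq)$ and $B=A/J$, and put $y_i=g_i-1$. The ideal $J$ contains $9$, the elements $3y_i$, and all monomials of degree three in the $y_i$. Hence
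\begin{equation}\label{eq:size} |B|\leq 3^{\binom{m+2}2+1}. \end{equation}

To $g\in\SL_n(A,J)$ we attach the function
\[ \theta(g)\colon\F_3^m\to\Z/3,\qquad \mathbf a\mapsto[\chi_{\mathbf a}(g)]\in SK_1(\cO,\fq). \]
The map $\theta$ is a homomorphism. If $g$ is obtained by lifting a word that represents $\xi\in K_2(B)$, then $\theta(g)(\mathbf a)=\partial(\chi_{\mathbf a*}\xi)$. Take $\xi=\{g_i,1+y_jy_k\}$ with $i<j<k$; this is a word in $x_{12}$ and $x_{21}$. Since
\[ \chi_{\mathbf a}(1+y_jy_k)\equiv(1+\pi^2)^{a_ja_k}\pmod\fq, \]
the corresponding function is $\mathbf a\mapsto a_ia_ja_k$. These $\binom m3$ functions are linearly independent. So $\theta$ takes at least $3^{\binom m3}$ values on $E_n(A)\cap\SL_n(A,J)$.

Now let $N=\wid_n(A)$. Each $g\in E_n(A)\cap\SL_n(A,J)$ is given by a word of length exactly $N$, if we allow zero entries. Modulo $J$ this word represents an element of $K_2(B)$, which determines $\theta(g)$. There are at most $(n^2|B|)^N$ such words over $B$. Therefore $3^{\binom m3}\leq(n^2|B|)^N$, and we conclude by \eqref{eq:size}.
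\end{proof}

\subsection{Primes with a condition on the order}\label{ssec:primes}
It remains to prove Claim \ref{claim}. The use of Kummer extensions to control the order of an element modulo a prime is classical; see \cite{Lenstra}, and \cite{MRS} for an application to bounded generation. The next Lemma shows that the only obstruction to the order condition we need comes from $K(a^{1/w})$.

\begin{lem}\label{lem:Kummer}
Let $K$ be a global field, and let $a\in K^\times$ have valuation $1$ at a finite place $\fr$ at which $w$ is a unit. Let $H/K$ be a finite abelian extension containing $a^{1/w}$, and let $\sigma\in\Gal(H/K)$ fix $a^{1/w}$. For every $s\geq 1$ there are infinitely many finite places $\fp$, unramified in $H$ and with Frobenius $\sigma$, such that $a$ is a unit at $\fp$ and its order in the residue field is prime to $s$.
\end{lem}
\begin{proof}
Let $\Sigma$ be the set of prime divisors of $s$ other than the characteristic of $K$. Let $\Gamma$ be the absolute Galois group of $K$, and let $\Gamma'$ be the closure of its commutator subgroup. For $\ell\in\Sigma$, choose compatible systems $(\zeta_k)$ of primitive $\ell^k$-th roots of unity and $(a_k)$ of $\ell^k$-th roots of $a$. Define $\chi_\ell\colon\Gamma\to\Z_\ell^\times$ and $c_\ell\colon\Gamma\to\Z_\ell$ by
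\[ \gamma\zeta_k=\zeta_k^{\chi_\ell(\gamma)},\qquad\gamma a_k=\zeta_k^{c_\ell(\gamma)}a_k. \]
Then $\gamma\mapsto\mat{\chi_\ell(\gamma)}{c_\ell(\gamma)}01$ is a continuous homomorphism. In particular,
\begin{equation}\label{eq:comm}
c_\ell(\delta\gamma\delta^{-1}\gamma^{-1})=(\chi_\ell(\delta)-1)\,c_\ell(\gamma)-(\chi_\ell(\gamma)-1)\,c_\ell(\delta).
\end{equation}
The restriction of $c_\ell$ to $\Gamma'$ is a homomorphism, and its image $C_\ell$ is an ideal of $\Z_\ell$. A closed subgroup of $\prod_{\ell\in\Sigma}\Z_\ell$ is the product of its projections. Hence $\Gamma'$ maps onto $\prod_{\ell\in\Sigma}C_\ell$. By the definition of $w$, there is $\delta_\ell\in\Gamma$ such that $\chi_\ell(\delta_\ell)-1$ generates the ideal $w\Z_\ell$.

Each $\chi_\ell$ has infinite image, so its kernel has Haar measure zero. We can thus lift $\sigma$ to an element $\gamma\in\Gamma$ with $\chi_\ell(\gamma)\neq 1$ for all $\ell\in\Sigma$. We check that
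\begin{equation}\label{eq:cocycle}
c_\ell(\gamma)\in C_\ell+(\chi_\ell(\gamma)-1)\Z_\ell\qquad\text{for all }\ell\in\Sigma.
\end{equation}
If $\ell\nmid w$, this follows from \eqref{eq:comm} with $\delta=\delta_\ell$, since $\chi_\ell(\delta_\ell)-1$ is a unit. Suppose that $\ell\mid w$. Then $\chi_\ell$ is unramified at $\fr$, while $K(a^{1/\ell})$ is ramified there. So an inertia group at $\fr$ contains an element $\tau$ with $\chi_\ell(\tau)=1$ and $c_\ell(\tau)\in\Z_\ell^\times$. Formula \eqref{eq:comm} for $\delta_\ell$ and $\tau$ gives $w\Z_\ell\subset C_\ell$. On the other hand, $\gamma$ fixes all the $w$-th roots of $a$, so $c_\ell(\gamma)\in w\Z_\ell$. This proves \eqref{eq:cocycle}.

Left multiplication of $\gamma$ by $\gamma'\in\Gamma'$ changes neither its restriction to $H$ nor the values $\chi_\ell(\gamma)$, and it adds $c_\ell(\gamma')$ to $c_\ell(\gamma)$. By \eqref{eq:cocycle}, we may therefore assume that
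\[ c_\ell(\gamma)=(1-\chi_\ell(\gamma))\,u_\ell,\qquad u_\ell\in\Z_\ell, \]
for all $\ell\in\Sigma$ simultaneously. Then $\gamma$ fixes $\zeta_k^{u_\ell}a_k$, which is an $\ell^k$-th root of $a$.

Choose $k$ such that $\chi_\ell(\gamma)\not\equiv 1\pmod{\ell^k}$ for all $\ell\in\Sigma$. Let $H'$ be the compositum of $H$ and the splitting fields of the polynomials $X^{\ell^k}-a$, $\ell\in\Sigma$. By Chebotarev's theorem, there are infinitely many places $\fp$, unramified in $H'$ and at which $a$ and all $\ell\in\Sigma$ are units, whose Frobenius in $H'$ is conjugate to $\gamma$. For such a place and for $\ell\in\Sigma$, the element $a$ is an $\ell^k$-th power in $k(\fp)^\times$, and $\ell^k$ does not divide the order of this group. So the order of $a$ is prime to $\ell$. If $K$ has characteristic $p>0$, this order is also prime to $p$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim}]
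First choose $z_1\in I$ so that the upper right entry $b$ of $Me_{12}(z_1)$ is non-zero. By the choice of $z_2$ we can then change the upper left entry $a$ by any element of $bI$. Fix a maximal ideal $\fr$ of $\cO$ that does not contain $bI$; note that $w\notin\fr$. By the Chinese remainder theorem, we can arrange that $a$ has valuation $1$ at $\fr$. This property is preserved if we add to $a$ an element of $J=bI\fr^2$.

If $\cO$ is not totally imaginary, fix a non-complex place $v_0\in S$. We arrange in addition that
\begin{equation}\label{eq:v0} [K_{v_0}(a^{1/w}):K_{v_0}]=w. \end{equation}
If $v_0$ is real, then $w=2$, and we make $a$ negative at $v_0$ by subtracting a large integer in $J$. If $v_0$ is finite, then $J$ contains elements of every sufficiently negative valuation at $v_0$. This follows from strong approximation for number fields, and from the Riemann--Roch theorem for function fields. We can thus make $v_0(a)$ prime to $w$, which gives \eqref{eq:v0}. The elements $z_1$ and $z_2$ are now fixed.

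Put $c_0=c+a$. This element is congruent to $1$ modulo $I$ and is prime to $a$. Consider the group of fractional ideals of $\cO$ prime to $aI$, modulo the principal ideals with a generator congruent to $1$ modulo $aI$. By class field theory, this group is finite and is isomorphic to $\Gal(H_0/K)$, where $H_0$ is the largest abelian extension of conductor dividing $aI$ in which all the places of $S$ split completely. Let $\sigma_0$ be the Artin symbol of $c_0\cO$. We show that $\sigma_0$ extends to an automorphism $\sigma$ of $H=H_0(a^{1/w})$ that fixes $a^{1/w}$.

Suppose that $\cO$ is not totally imaginary. The place $v_0$ splits completely in $H_0$, and by \eqref{eq:v0} its decomposition group in $K(a^{1/w})$ is the whole Galois group. The two fields therefore intersect in $K$, and $\sigma$ exists.

Suppose that $\cO$ is totally imaginary. Since $a\equiv 1\pmod{w^3}$, Hensel's lemma shows that $a$ is a $w$-th power at every place dividing $w$. Thus $K(a^{1/w})$ is unramified outside $a$ and tamely ramified at the primes dividing $a$, so it is contained in $H_0$. Moreover, all the local factors in the power reciprocity law \cite[Theorem VI.8.3]{Neukirch} for $a$ are trivial. It follows that $\bigl(\frac{-1}a\bigr)_w=1$ and $\bigl(\frac a{c_0}\bigr)_w=\bigl(\frac{c_0}a\bigr)_w$. As $bc_0\equiv-1\pmod a$, we obtain
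\[ \frac{\sigma_0(a^{1/w})}{a^{1/w}}=\Bigl(\frac a{c_0}\Bigr)_w=\Bigl(\frac{c_0}a\Bigr)_w=\Bigl(\frac ba\Bigr)_w^{-1}=\kappa(M)^{-1}=1. \]
Here we used that $e_{12}(z_1)$ and $e_{21}(z_2)$ have trivial class in $SK_1(\cO,I)$. So we can take $\sigma=\sigma_0$.

Given $s$, Lemma \ref{lem:Kummer} now provides a maximal ideal $\fp$ of $\cO$, prime to $aI$ and in the ray class of $c_0\cO$, modulo which the order of $a$ is prime to $s$. Being in this class, $\fp$ has a generator $c'\equiv c_0\pmod{aI}$. Writing $c'=c_0+az_3$ with $z_3\in I$ completes the proof.
\end{proof}

\end{document}
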